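\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage[top=1in, bottom=1.25in, left=1.25in, right=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Testing halfspaces on the Boolean cube takes $\Theta(1/\eps)$ queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Matulef, O'Donnell, Rubinfeld and Servedio \cite{mors} showed that $\mathrm{poly}(1/\eps)$ queries suffice to test whether a function on $\{\pm1\}^n$ is a halfspace or is $\eps$-far from every halfspace, however large $n$ may be. At least $\Omega(1/\eps)$ queries are needed, and the correct dependence on $\eps$ has remained open.

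We prove that the answer is $\Theta(1/\eps)$. Our tester has one-sided error and runs in polynomial time. It is adaptive, and it has to be: we show that every non-adaptive tester, even with two-sided error, needs $\omega(1/\eps)$ queries.
\end{abstract}

\section{Introduction}

We write $X_n=\{\pm1\}^n$ for the Boolean cube and $\mu$ for the uniform measure on it. Expectations and $L^p$ norms of functions on a cube refer to this measure. Each point is given an extra coordinate $x_0=1$, so that the affine functions on $X_n$ are the functions $w\cdot x$ with $w\in\R^{n+1}$.

A \emph{halfspace} is a function $\sign(w\cdot x)$, where $\sign(0)=1$. By increasing $w_0$ slightly we can always arrange that $w\cdot x$ vanishes nowhere on the cube. A set of points with labels in $\{\pm1\}$ is \emph{separable} if some halfspace agrees with all of the labels. By Sauer's lemma, the signs of linear functions on $\R^d$ give at most $(p+1)^d$ labellings of any $p$ points. In particular there are at most $2^{(n+1)^2}$ halfspaces on $X_n$.

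The function to be tested is always $f:X_n\to\{\pm1\}$. It is \emph{$\eps$-far} if $\mu\{f\ne g\}\ge\eps$ for every halfspace $g$. We set
\begin{equation}
\delta=\eps/2,\qquad k=\lceil\ln(1/\delta)\rceil ,
\end{equation}
so that $e^{-k}\le\delta$. We assume that $\eps$ is smaller than a suitable absolute constant $\eps_0$. This loses nothing in our upper bounds, since for larger $\eps$ we may run the tester for a fixed smaller value. All implied constants are absolute, and $o(\cdot)$ refers to the limit $\eps\to0$, uniformly in $n$ and $f$.

For $\varphi:X_n\to\R$ we write $\varphi=\sum_{S\subseteq[n]}\hat\varphi(S)x_S$ for the Fourier expansion, and $\varphi^{\le j}$ for the sum of the terms with $|S|\le j$. The Euclidean norm of a vector is $|v|$. The operator and Frobenius norms of a matrix are $\|A\|$ and $\|A\|_F$.

\section{Conditions on testers}

\begin{defn}[Tester]
An $\eps$-tester is a randomised algorithm which may query the value of $f$ at points of its choice. It must accept every halfspace with probability at least $2/3$, and reject every $\eps$-far function with probability at least $2/3$.
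\end{defn}

Two further conditions may be imposed.

\begin{defn}[One-sided error]
A tester has one-sided error if it accepts every halfspace with probability $1$.
\end{defn}

\begin{defn}[Non-adaptivity]
A tester is non-adaptive if it chooses all of its queries before seeing any answers.
\end{defn}

The tester of \cite{mors} has two-sided error and makes $\mathrm{poly}(1/\eps)$ queries. It rests on the relation between the mean of a halfspace and its degree-one Fourier weight, both of which it estimates to accuracy polynomial in $\eps$. Later work has treated other distributions and other models, including rotation-invariant distributions \cite{harms}, relative error \cite{relative} and distribution-robust testing \cite{robust}. To our knowledge the bound of \cite{mors} for the cube has not been improved.

In the other direction, $\Omega(1/\eps)$ queries are needed for any non-trivial property \cite{bg}. Bshouty and Haddad \cite{bh} recently matched this bound, for small $\eps$, for many classes that are approximated by small juntas. Halfspaces are not of this kind, as the majority function shows.

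Our testers reduce the number of variables by identifying them with one another, up to sign.

\begin{defn}[Random minor]
Choose $h:[n]\to[m]$ and $\sigma\in\{\pm1\}^n$ uniformly and independently. The random minor with $m$ variables is the map $\Phi:X_m\to X_n$ given by
\begin{equation}
(\Phi y)_0=y_0,\qquad (\Phi y)_i=\sigma_i\,y_{h(i)}\quad(1\le i\le n).
\end{equation}
We also regard $\Phi$ as an $(n+1)\times(m+1)$ matrix.
\end{defn}

If $f$ is a halfspace then so is $f\circ\Phi$. For each fixed $y$, the point $\Phi y$ is uniform and independent of $h$. Random minors were used to test and correct low-degree polynomials on the cube by Bafna, Srinivasan and Sudan \cite{bss} and by Amireddy et al.\ \cite{abpss}.

\section{Tools for working with minors and crossovers}\label{sec:tools}

The sets that matter to us have measure about $\delta$, while our minors have only $\mathrm{poly}(k)$ variables. We therefore need estimates whose errors are small relative to $\delta$. These come from hypercontractivity, which we quote from \cite[Chapters 9 and 10]{odonnell}.

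\begin{lem}[Hypercontractivity]\label{hyper}
\begin{enumerate}[(i)]
\item For $\varphi:X_n\to\R$ we have $\sum_S k^{-|S|}\hat\varphi(S)^2\le\|\varphi\|_{1+1/k}^2$.
\item For $p\ge2$ we have $\|v\cdot x\|_p\le\sqrt p\,|v|$.
\item Consider a product of finite probability spaces, in each of which every outcome has probability at least $\lambda$. If $p>2$ and $0\le\varrho\le(p-1)^{-1/2}\lambda^{1/2-1/p}$, then the noise operator satisfies $\|T_\varrho\varphi\|_2\le\|\varphi\|_{p/(p-1)}$.
\end{enumerate}
\end{lem}

For a function $\alpha$ from a cube to $[0,1]$ we define
\begin{equation}
\|g\|_{\alpha,p}=\bigl(\delta^{-1}\E[\alpha|g|^p]\bigr)^{1/p}.
\end{equation}
We call $\alpha:X_n\to[0,1]$ a \emph{weight} if $\E\alpha=\delta$.

\begin{lem}\label{weighted}
\begin{enumerate}[(i)]
\item If $\alpha$ is a weight and $\varphi=\alpha g$, then $\sum_Sk^{-|S|}\hat\varphi(S)^2\le e^2\delta^2\|g\|_{\alpha,2}^2$.
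\item If $\alpha$ maps a cube to $[0,1]$ and $\E\alpha\le2\delta$, then $\|v\cdot x\|_{\alpha,4}\le4\sqrt k\,|v|$.
\end{enumerate}
\end{lem}

\begin{proof}
With $p=1+1/k$ we have $\|\varphi\|_p\le\delta^{1/p}\|g\|_{\alpha,p}\le e\delta\|g\|_{\alpha,2}$, and (i) follows from Lemma \ref{hyper}(i). For (ii), H\"older's inequality and Lemma \ref{hyper}(ii) give
\[
\E[\alpha(v\cdot x)^4]\le(2\delta)^{1-1/k}\|v\cdot x\|_{4k}^4\le32e\,\delta k^2|v|^4.\qedhere
\]
\end{proof}

The next lemma says that passing to a minor almost commutes with taking the low-degree part. The case $j=0$ is a relative-error version of the sampling lemma for random subcubes in \cite{abpss}.

\begin{lem}\label{commute}
Let $\alpha$ be a weight, $\varphi=\alpha g$ and $j\in\{0,1,2\}$. For a random minor with $m\ge k^5$ variables,
\begin{equation}
\E_\Phi\bigl\|(\varphi\circ\Phi)^{\le j}-\varphi^{\le j}\circ\Phi\bigr\|_2^2=O\bigl(k^6\delta^2\|g\|_{\alpha,2}^2/m\bigr).
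\end{equation}
\end{lem}

\begin{proof}
Let $h[S]$ be the set of values that $h$ takes an odd number of times on $S$. Then $x_S\circ\Phi=\sigma_Sy_{h[S]}$. The difference in the statement is the sum of $\hat\varphi(S)\sigma_Sy_{h[S]}$ over the sets with $|S|>j\ge|h[S]|$. Averaging over $\sigma$ removes the cross terms, so the left hand side equals
\[
\sum_{|S|>j}\hat\varphi(S)^2p_{|S|},
\]
where $p_d$ is the probability that $|h[S]|\le j$ for a set of size $d$. Put $d_0=2k+6$.

Suppose that $j<d<d_0$, and let $a=\lceil(d-j)/2\rceil\ge1$. If $|h[S]|\le j$, then at least $a$ elements of $S$ receive the same value as an earlier element. Hence $p_d\le\binom da(d/m)^a\le(d^2/m)^a$. Since $d\le2a+2$,
\[
k^dp_d\le k^2(k^2d_0^2/m)^a=O(k^6/m).
\]
Lemma \ref{weighted}(i) now bounds the contribution of these sizes.

Suppose instead that $d\ge d_0$, and let $\bar y=(y_1+\dots+y_m)/m$. For any $S'\subseteq[m]$,
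\[
\Pr[h[S]=S']=\E_y[y_{S'}\bar y^{\,d}]\le\E_y[\bar y^{\,d_0}]\le(d_0/m)^{k+3}.
\]
There are at most $m^2$ sets $S'$ of size at most $2$, so $p_d\le d_0^3e^{-k}/m\le d_0^3\delta/m$. By Parseval's identity $\sum_S\hat\varphi(S)^2\le\delta\|g\|_{\alpha,2}^2$, which bounds the remaining contribution.
\end{proof}

As a matrix, $\Phi^T$ is the CountSketch of \cite{ccf}. Part (i) of the following lemma is its usual second moment estimate, and part (ii) follows by a standard decoupling argument.

\begin{lem}\label{sketch}
Let $\Phi$ be a random minor with $m$ variables.
\begin{enumerate}[(i)]
\item For any matrix $B$ with $n+1$ columns, $\E\|B\Phi\Phi^TB^T-BB^T\|_F^2\le2\|B\|_F^4/m$.
\item For any symmetric $(n+1)\times(n+1)$ matrix $A$,
\[
\E\|\Phi^TA\Phi\|\le5\|A\|+8m^{-1/4}\|A\|_F+2m^{-1/2}\sum_i|A_{ii}|.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $b_i$ be the columns of $B$. The matrix in (i) is the sum over $1\le i<j\le n$ of $\sigma_i\sigma_j\one\{h(i)=h(j)\}(b_ib_j^T+b_jb_i^T)$. The random coefficients are orthogonal with second moment $1/m$, and (i) follows. We deduce that
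\begin{equation}\label{eq:op}
\E\|B\Phi\|^2\le\|B\|^2+\sqrt{2/m}\,\|B\|_F^2,\qquad \E\|B\Phi\|_F^2=\|B\|_F^2.
\end{equation}

For (ii), let $A_0$ be the diagonal part of $A$. Then $\|\Phi^TA_0\Phi\|\le\||A_0|^{1/2}\Phi\|^2$, whose expectation is at most $\|A\|+\sqrt{2/m}\sum_i|A_{ii}|$ by (\ref{eq:op}).

For $J\subseteq\{0,\dots,n\}$, let $A_J$ keep the entries of $A$ with row in $J$ and column outside $J$, and be zero elsewhere. Then $A-A_0=4\E_JA_J$ for uniform $J$. In $\Phi^TA_J\Phi$ the two copies of $\Phi$ contribute disjoint, and therefore independent, sets of rows. Two applications of (\ref{eq:op}) give
\[
\E\|\Phi^TA_J\Phi\|^2\le\|A\|^2+2\sqrt{2/m}\,\|A\|_F^2.
\]
Taking square roots and adding the contributions proves (ii).
\end{proof}

Our other tool splits two points into halves and recombines them.

\begin{defn}[Crossovers]
Let $h:[n]\to[m]$, $I\subseteq[m]$ and $x,z\in X_n$. The crossover $(x,z)_I$ is the point which agrees with $x$ on $h^{-1}(I)$ and with $z$ elsewhere. For $\tau\in\{\pm1\}$, we let $Q^h_\tau(x,z)$ be the fraction of sets $I$ for which
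\[
f((x,z)_I)=f((x,z)_{I^c})=\tau ,
\]
and we let $Q_\tau(x,z)=\E_hQ^h_\tau(x,z)$ for uniform $h$.
\end{defn}

Both quantities are symmetric in $x$ and $z$. The first part of the next lemma is the classical $2$-asummability of threshold functions \cite{elgot}.

\begin{lem}\label{cross}
\begin{enumerate}[(i)]
\item If $f$ is a halfspace and $f(x)=f(z)=-\tau$, then $Q^h_\tau(x,z)=0$ for all $h$.
\item For any $f$ and $t>0$, and independent uniform $x$ and $z$,
\[
\Pr[f(x)=f(z)=\tau\text{ and }Q_\tau(x,z)\le t]\le4t.
\]
\item For any $f$, $x$ and $z$, and $m\ge2$, we have $\Var_hQ^h_\tau(x,z)\le m^{-1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) holds because $(x,z)_I+(x,z)_{I^c}=x+z$.

For (ii), fix $h$. The subsets $I$ form a group under symmetric difference, which acts on pairs $(x,z)$ by exchanging the coordinates in $h^{-1}(I)$. On each orbit $Q^h_\tau$ is constant, and equals the fraction of pairs in that orbit with both labels $\tau$. So the probability that both labels are $\tau$ and $Q_\tau^h\le2t$ is at most $2t$. By Markov's inequality, a pair with $Q_\tau\le t$ has $Q^h_\tau\le2t$ for at least half of all $h$. Averaging over $h$ gives (ii).

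For (iii), write $Q^h_\tau(x,z)=\E_IF(h^{-1}(I))$, where $F$ is a $\{0,1\}$-valued function on subsets of $[n]$. The variance equals
\[
\E_{I,I'}\Cov_h\bigl(F(h^{-1}(I)),F(h^{-1}(I'))\bigr).
\]
The covariance is zero if $I$ or $I'$ is empty or equal to $[m]$. Otherwise the pairs $(\one\{h(i)\in I\},\one\{h(i)\in I'\})$ are independent over $i$, with a common correlation coefficient $c$. In the two biased Fourier bases the covariance is $\sum_{S\ne\emptyset}c^{|S|}\hat F_I(S)\hat F_{I'}(S)$, which is at most $|c|/4$ by the Cauchy--Schwarz inequality. Given $|I|$ and $|I'|$, the size of $I\cap I'$ is hypergeometric, and its variance gives $\E c^2=1/(m-1)$. The result follows.
\end{proof}

\section{Summary of results}

Section \ref{sec:nonadaptive} concerns non-adaptive testers. Theorem \ref{minor} shows that a random minor with $\mathrm{poly}(k)$ variables preserves the distance from halfspaces up to a factor $\mathrm{poly}(k)$. Sampling from such a minor gives Corollary \ref{naupper}, a non-adaptive tester with $\mathrm{polylog}(1/\eps)/\eps$ queries. Some extra factor is unavoidable: Theorem \ref{nalower} shows that every non-adaptive tester needs
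\[
\Omega\left(\frac1\eps\sqrt{\frac{\log(1/\eps)}{\log\log(1/\eps)}}\right)
\]
queries. We do not determine the best power of the logarithm for non-adaptive testers.

Section \ref{sec:adaptive} contains the main result, Theorem \ref{main}: there is an adaptive tester with one-sided error that makes $O(1/\eps)$ queries, and this is optimal. It draws the same sample as the non-adaptive tester, but uses crossovers to infer almost all of the labels. The inference may fail on a set of measure $\delta$, which is more than the distance that Theorem \ref{minor} guarantees in the minor. We overcome this by fixing the exceptional set before the minor is drawn, and proving Theorem \ref{minor} in a form which allows such a set to be ignored.

We have not tried to optimise the powers of $k$. As a result $\eps_0$ is extremely small, and the constant in $O(1/\eps)$ for larger $\eps$ is correspondingly large.

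\section{Random minors and non-adaptive testers}\label{sec:nonadaptive}

\begin{thm}\label{minor}
Let $U\subseteq X_n$, and suppose that every halfspace disagrees with $f$ on a subset of $U$ of measure at least $\delta$. Let $m\ge k^{30}$. Then there is a weight $\alpha$, vanishing outside $U$, with the following property. With probability at least $0.99$ over a random minor $\Phi$ with $m$ variables, every halfspace $g$ on $X_m$ satisfies
\begin{equation}
\E_y\bigl[\alpha(\Phi y)\,\one\{g(y)\ne f(\Phi y)\}\bigr]\ge\delta k^{-9}.
\end{equation}
\end{thm}

\begin{proof}
There are finitely many halfspaces on $X_m$. So there is $W\ge2$ such that each of them can be written as $\sign(w\cdot y)$, with $|w|\le W$ and $|w\cdot y|\ge1$ on $X_m$. Put $\zeta=W^{-2}$.

We first find a dual certificate that $f$ is far from halfspaces. It may lie very close to a hyperplane, so we rescale its points until it is well spread in every direction, relative to its own width in that direction. This is a variant of Forster's transform \cite{forster}, applied only to the few directions in which the certificate is thin. Diakonikolas, Iakovidis and Ma \cite{dim} also combine the hinge loss with the scarcity of thin directions on the cube, in their algorithm for robust learning.

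\begin{lem}\label{certificate}
There are a weight $\alpha$ vanishing outside $U$ and a function $\rho:X_n\to(0,1]$ such that, with
\begin{equation}\label{eq:M}
M=\delta^{-1}\E[\alpha\rho^2xx^T],\qquad\theta=\delta^{-1}\E[\alpha\rho^2],\qquad N=M-\theta I,
\end{equation}
the following hold:
\begin{enumerate}[(i)]
\item $\E[\alpha\rho fx]=0$;
\item $\theta\ge1/2$ and $\|N\|_F\le4k$;
\item if $v$ is a unit eigenvector of $M$ with eigenvalue $\lambda$, then $\|\rho\,(v\cdot x)\|_{\alpha,4}\le33k\sqrt{\lambda+\zeta}$.
\end{enumerate}
\end{lem}

\begin{proof}
For a positive function $\rho$, let $\mathcal A(\rho)$ be the set of weights which vanish outside $U$ and satisfy (i). Linear programming duality gives
\[
\max\{\E\alpha:0\le\alpha\le\one_U,\ \E[\alpha\rho fx]=0\}=\min_w\E\bigl[\one_U\,(1-\rho f\,w\cdot x)_+\bigr].
\]
The integrand on the right is at least $1$ at each point of $U$ where $\sign(w\cdot x)\ne f(x)$. So the common value is at least $\delta$. Scaling down a maximiser shows that $\mathcal A(\rho)$ is non-empty.

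For a matrix $P$ with $0\preceq P\preceq\zeta^{-1}I$, put $\rho_P(x)=(1+x^TPx)^{-1/2}$. Given $P$ and a weight $\alpha$, define $M$ by (\ref{eq:M}) with $\rho=\rho_P$, and set
\[
P_0=\bigl((M+\zeta I)^{-1}-4I\bigr)_+,\qquad \Gamma(\alpha,P)=\frac{P_0}{2+2\tr(P_0M)}.
\]
Here $(\cdot)_+$ replaces negative eigenvalues by zero. The map $\Gamma$ is continuous, and $0\preceq\Gamma\preceq\zeta^{-1}I$. The correspondence
\[
(\alpha,P)\longmapsto\mathcal A(\rho_P)\times\{\Gamma(\alpha,P)\}
\]
acts on a compact convex set, and has closed graph and non-empty convex values. By Kakutani's theorem it has a fixed point $(\alpha,P)$. We take $\rho=\rho_P$, so that (i) holds.

Since $1-\rho^2=\rho^2x^TPx$, we have $1-\theta=\tr(PM)\le1/2$. The matrix $N$ has zero diagonal. Its other entries are the Fourier coefficients of $\alpha\rho^2/\delta$ of degrees one and two, each occurring twice. So $\|N\|_F^2\le2e^2k^2$ by Lemma \ref{weighted}(i), which proves (ii).

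By (ii), at most $256k^2$ eigenvalues of $M$ are below $1/4$. Each contributes at most $1$ to $\tr(P_0M)$, and the others contribute nothing. Hence $P\succeq P_0/(514k^2)$. If $\lambda+\zeta\le1/8$ then $P_0\succeq vv^T/(2(\lambda+\zeta))$, so at every point
\[
\rho^2(v\cdot x)^2\le1028k^2(\lambda+\zeta)\,\rho^2x^TPx\le1028k^2(\lambda+\zeta).
\]
This gives (iii) in that case. If $\lambda+\zeta>1/8$ then (iii) follows from Lemma \ref{weighted}(ii).
\end{proof}

Take an orthonormal eigenbasis of $M$. Let $v_1,\dots,v_r$ be those of its members whose eigenvalues $\lambda_a$ satisfy $|\lambda_a-\theta|>10^{-4}$. By Lemma \ref{certificate}(ii), $r=O(k^2)$. We define
\[
g_a(x)=\frac{\rho(x)\,(v_a\cdot x)}{\sqrt{\lambda_a+\zeta}},
\]
so that $\|g_a\|_{\alpha,4}\le33k$. A prime on a function will denote composition with $\Phi$. For functions on $X_m$ we write $\langle\varphi,\psi\rangle=\delta^{-1}\E[\alpha'\varphi\psi]$. Finally, $\mathcal B\subseteq\R^{m+1}$ is the orthogonal complement of $\Phi^Tv_1,\dots,\Phi^Tv_r$.

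\begin{lem}\label{transfer}
Let $\eta=k^{-7}$. With probability at least $0.99$, the following hold for all $a,a'\le r$ and all $b\in\mathcal B$:
\begin{enumerate}[(a)]
\item $\E\alpha'\le2\delta$, $\langle\rho',\rho'\rangle\ge1/4$ and $\sum_a\|g_a'\|_{\alpha',4}^4=O(k^6)$;
\item $\bigl|\langle g'_a,g'_{a'}\rangle-\one\{a=a'\}\lambda_a/(\lambda_a+\zeta)\bigr|\le\eta$ and $|\langle f',g_a'\rangle|\le\eta$;
\item $|\langle g'_a,\rho'\,(b\cdot y)\rangle|\le\eta|b|$ and $|\langle f',\rho'\,(b\cdot y)\rangle|\le\eta|b|$;
\item $\|\rho'\,(b\cdot y)\|_{\alpha',2}^2\ge|b|^2/4$;
\item $\bigl|\sum_ac_a\Phi^Tv_a\bigr|^2\ge|c|^2/2$ for all $c\in\R^r$.
\end{enumerate}
\end{lem}

\begin{proof}
We apply Lemma \ref{commute} in the following cases:
\begin{itemize}
\item $j=0$, with $g$ equal to $1$, $\rho^2$, $g_ag_{a'}$ or $fg_a$;
\item $j=1$, with $g$ equal to $\rho g_a$ or $\rho f$;
\item $j=2$, with $g=\rho^2$.
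\end{itemize}
There are $O(k^4)$ cases, and each has $\|g\|_{\alpha,2}^2=O(k^4)$. The expected squared errors therefore add up to $O(\delta^2k^{-16})$. With probability $1-o(1)$, every one of the errors has $L^2$ norm at most $\eta\delta$.

The cases with $j=0$, together with Lemma \ref{certificate}, give (b) and the first two claims of (a). The sum in (a) has expectation at most $r(33k)^4$. So it is $O(k^6)$ with probability at least $0.999$.

For (c), note that $(\alpha\rho f)^{\le1}=0$ by Lemma \ref{certificate}(i), and that
\[
(\alpha\rho g_a)^{\le1}=\frac{\delta\,(Mv_a)\cdot x}{\sqrt{\lambda_a+\zeta}}
\]
is a multiple of $v_a\cdot x$. After composition with $\Phi$, both are orthogonal to $b\cdot y$ in $L^2(X_m)$. Thus (c) follows from the cases with $j=1$.

For (d), let $\widetilde M=\delta^{-1}\E[\alpha'\rho'^2yy^T]$. We have $(\alpha\rho^2)^{\le2}=\delta(\theta+\frac12x^TNx)$. So the case $j=2$ shows that the off-diagonal part of $\widetilde M-\Phi^TN\Phi$ has Frobenius norm $O(\eta)$. The diagonal entries of $\widetilde M$ all equal $\langle\rho',\rho'\rangle$, which is within $\eta$ of $\theta$. As $N$ has zero diagonal, the squares of the diagonal entries of $\Phi^TN\Phi$ have expected sum at most $2\|N\|_F^2/m$. Hence, with probability $1-o(1)$,
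\begin{equation}\label{eq:localM}
\|\widetilde M-\theta I-\Phi^TN\Phi\|=o(1).
\end{equation}
Write $N=N_1+N_2$, where $N_1=\sum_a(\lambda_a-\theta)v_av_a^T$. Then $\|N_2\|\le10^{-4}$, $\|N_2\|_F\le4k$ and
\[
\sum_i|(N_2)_{ii}|=\sum_i|(N_1)_{ii}|\le\sum_a|\lambda_a-\theta|=O(k^2).
\]
Lemma \ref{sketch}(ii) gives $\E\|\Phi^TN_2\Phi\|\le5\cdot10^{-4}+o(1)$. So $\|\Phi^TN_2\Phi\|\le1/5$ with probability at least $0.997$. For $b\in\mathcal B$ we have $N_1\Phi b=0$, and (\ref{eq:localM}) then gives $b^T\widetilde Mb\ge(\frac12-\frac15-o(1))|b|^2$. This proves (d).

Part (e) holds with probability $1-o(1)$ by Lemma \ref{sketch}(i), applied to the matrix with rows $v_a^T$.
\end{proof}

Fix a minor for which Lemma \ref{transfer} holds. Let $g=\sign(w\cdot y)$ be a halfspace on $X_m$, with $|w|\le W$ and $|w\cdot y|\ge1$. We decompose
\[
w=\sum_a\frac{c_a}{\sqrt{\lambda_a+\zeta}}\,\Phi^Tv_a+b,\qquad b\in\mathcal B,
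\]
and consider the function
\[
G=f'\rho'\,(w\cdot y)=f'\Bigl(\sum_ac_ag_a'+\rho'\,(b\cdot y)\Bigr).
\]
It is negative exactly where $g\ne f'$. Put $\Delta=\|G\|_{\alpha',2}$. By (a) we have $\Delta^2\ge1/4$. Together with (e), this gives
\[
\sum_a\frac{\zeta c_a^2}{\lambda_a+\zeta}\le2\zeta|w|^2\le8\Delta^2.
\]
On the other hand, (b), (c) and (d) give
\[
\sum_a\frac{\lambda_ac_a^2}{\lambda_a+\zeta}+\frac{|b|^2}4\le\Delta^2+\eta r|c|^2+2\eta\sqrt r\,|c||b|.
\]
Adding these inequalities, and using $\eta r=o(1)$, we obtain $|c|^2+|b|^2=O(\Delta^2)$.

We can now bound the mean and the fourth moment of $G$. By (b) and (c),
\[
|\langle G,1\rangle|\le\eta(\sqrt r\,|c|+|b|)=O(k^{-6}\Delta).
\]
By (a) and Lemma \ref{weighted}(ii),
\[
\|G\|_{\alpha',4}\le|c|\Bigl(r\sum_a\|g_a'\|_{\alpha',4}^4\Bigr)^{1/4}+4\sqrt k\,|b|=O(k^2\Delta).
\]
H\"older's inequality gives $\|G\|_{\alpha',1}\ge\Delta^3/\|G\|_{\alpha',4}^2=\Omega(k^{-4}\Delta)$. So the negative part $G_-$ satisfies
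\[
\|G_-\|_{\alpha',1}=\tfrac12\bigl(\|G\|_{\alpha',1}-\langle G,1\rangle\bigr)=\Omega(k^{-4}\Delta).
\]
By the Cauchy--Schwarz inequality, $\|G_-\|_{\alpha',1}^2\le\Delta^2\,\delta^{-1}\E[\alpha'\one\{G<0\}]$. Therefore $\E[\alpha'\one\{G<0\}]=\Omega(\delta k^{-8})$, and Theorem \ref{minor} follows.
\end{proof}

From now on we write $m_0=k^{30}$. A \emph{standard sample} consists of $\lceil k^{70}/\delta\rceil$ independent uniform points of $X_{m_0}$.

\begin{lem}\label{net}
Let $V\subseteq X_{m_0}$ be a labelled set, and suppose that every halfspace disagrees with the labels on a subset of measure at least $\delta k^{-9}/2$. Then with probability $1-o(1)$, the points of a standard sample which lie in $V$ are not separable.
\end{lem}

\begin{proof}
A given halfspace agrees with all of these points with probability at most $e^{-k^{61}/2}$, and there are at most $2^{(k^{30}+1)^2}$ halfspaces.
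\end{proof}

Take $U=X_n$ in Theorem \ref{minor}, query a standard sample in a random minor with $m_0$ variables, and reject if it is not separable. This gives:

\begin{cor}\label{naupper}
There is a non-adaptive $\eps$-tester with one-sided error that makes $\mathrm{polylog}(1/\eps)/\eps$ queries.
\end{cor}

No non-adaptive tester can bring this down to $O(1/\eps)$.

\begin{thm}\label{nalower}
If $n\ge2\log_2(1/\eps)$, then every non-adaptive $\eps$-tester makes
\[
\Omega\bigl(\eps^{-1}\sqrt{\log(1/\eps)/\log\log(1/\eps)}\bigr)
\]
queries.
\end{thm}

\begin{proof}
Let $d=\lfloor\frac12\log_2(1/\eps)\rfloor$. We first find a hyperplane which meets $X_d$ in many nearly orthogonal points. Put $H=\lfloor2^d/(4d^4)\rfloor$. Choose $w_1,\dots,w_d\in\{1,\dots,H\}$ and $x^*\in X_d$ uniformly and independently, and define
\[
\ell(x)=\sum_{i=1}^dw_i(x_i-x_i^*),\qquad Y=\{x\in X_d:\ell(x)=0\}.
\]
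The sum $\sum_iw_ix_i$ takes at most $dH+1$ values, so $\Pr[|Y|<d^3]\le d^3(dH+1)2^{-d}\le1/3$.

No three points of the cube are collinear. Hence two given distinct points both lie in $Y$ with probability at most $H^{-2}+2^{1-d}H^{-1}\le2H^{-2}$. By Hoeffding's inequality, at most $2d^{-12}4^d$ pairs have $|x\cdot x'|>6\sqrt{d\ln d}$. The expected number of such pairs of distinct points in $Y$ is $O(d^{-4})$. We can therefore fix $\ell$ so that $|Y|\ge d^3$ and $Y$ contains no such pair.

Define $f_0=\sign\ell$ outside $Y$. On $Y$ we choose the values of $f_0$ in one of two ways.
\begin{enumerate}
\item Set $f_0(x)=\sign(\xi\cdot x)$, for a standard Gaussian vector $\xi\in\R^{d+1}$. Then $f_0$ is a halfspace, given by adding a small multiple of $\xi\cdot x$ to $\ell$.
\item Choose the values uniformly and independently. Except with probability $2^{(d+1)^2}e^{-|Y|/8}=o(1)$, the function $f_0$ then differs from every halfspace at $|Y|/4$ or more points.
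\end{enumerate}
Choose an integer $j\ge0$ with $4\eps\le2^{-d-j}|Y|<8\eps$, and note that $d+j\le n$. Let $f(x)=f_0(x_1,\dots,x_d)$ if $x_{d+1}=\dots=x_{d+j}=1$, and $f(x)=-1$ otherwise. Finally, negate each of the $n$ variables independently with probability $1/2$. In the first case $f$ is a halfspace. In the second it is $\eps$-far with probability $1-o(1)$.

Fix any $s$ queries. Each of them reads a value of $f_0$ on $Y$ with probability less than $8\eps$. So with probability at least $0.9$ over the negations, they read at most $80\eps s$ of these values. All other answers are the same in the two cases.

The values read are the signs of a centred Gaussian vector. Its covariance is $I$ in the second case. In the first case it is a matrix $\Sigma$ with unit diagonal and
\[
\|\Sigma-I\|_F\le480\,\eps s\sqrt{(\ln d)/d}.
\]
Suppose that the right hand side is at most $1/10$. Then the relative entropy of the two Gaussian vectors is $\frac12(\tr(\Sigma-I)-\ln\det\Sigma)\le\frac12\|\Sigma-I\|_F^2$. By Pinsker's inequality their total variation distance is at most $1/20$. So the acceptance probabilities in the two cases differ by at most $0.15$, whereas a tester needs a difference of $1/3-o(1)$. Hence $s=\Omega(\eps^{-1}\sqrt{d/\ln d})$.
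\end{proof}

\section{Crossovers and an adaptive tester with $O(1/\eps)$ queries}\label{sec:adaptive}

We want to label a standard sample while querying only a vanishing fraction of it. By Lemma \ref{cross}(ii), most points $x$ with label $\tau$ have $Q_\tau(x,z)$ bounded away from zero for most $z$ with label $\tau$. We treat this as evidence that $f(x)=\tau$. It is cheap to evaluate, because each crossover depends on only half of $x$.

The evidence can mislead. However, if it does so on a set of measure $\delta$, then $O(1/\delta)$ queries will find a misleading point. This point has label $-\tau$, and its crossovers with most points of label $\tau$ often both have label $\tau$. By Lemma \ref{cross}(i), it supplies evidence which can never mislead when $f$ is a halfspace. So the expensive search needs to succeed only once for each sign.

Inferring labels in order to save queries is a familiar idea in active learning; see \cite{klmz}. In Gaussian space, Diakonikolas, Kane and Ma \cite{dkm} similarly use membership queries near a rare example to avoid paying for further rare examples.

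We fix the parameters
\begin{equation}
m=k^{1600},\qquad L=k^{73},\qquad\gamma=k^{-145},\qquad K=k^2/\gamma^2,
\end{equation}
and $Q_\tau$ always refers to this value of $m$.

\begin{defn}[States]
A state consists of two lists $Z_{+1},Z_{-1}$ of points of $X_n$, of total length at most $L+2$, and two thresholds $t_{+1},t_{-1}\in\{12\gamma,6\gamma\}$. Its scores are
\[
q_\tau(x)=\min_{z\in Z_\tau}Q_\tau(x,z),
\]
where a minimum over an empty list is always taken to be $1$. Its sets of misleading and doubtful points are, respectively,
\begin{align*}
R&=\bigcup_\tau\{x:f(x)=-\tau,\ q_\tau(x)\ge t_\tau-\gamma\},\\
D&=\bigcup_\tau D_\tau,\qquad D_\tau=\{x:f(x)=\tau,\ q_\tau(x)<t_\tau+\gamma\}.
\end{align*}
\end{defn}

These sets depend only on $f$ and the state, and not on any minor. Our first task is to estimate the scores throughout a minor.

Given a minor $\Phi$ with $m$ variables, a point $z\in X_n$ and $v\in\{-1,0,1\}^m$, let $\Phi_z(v)\in X_n$ have $i$th coordinate
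\[
\sigma_iv_{h(i)}+z_i(1-v_{h(i)}^2).
\]
If $f$ is a halfspace, then $f\circ\Phi_z$ is the sign of a nowhere vanishing affine function of the $2m$ quantities $v_j$ and $v_j^2$. For $u\in X_m$, let $u^I$ be obtained from $u$ by setting the coordinates in $[m]\setminus I$ to zero. Then
\begin{equation}\label{eq:erase}
(\Phi u,z)_I=\Phi_z(u^I).
\end{equation}
For uniform $u$ and $I$, the vector $u^I$ has the product law $\pi$ which gives $-1,0,1$ the probabilities $\frac14,\frac12,\frac14$.

\begin{defn}[Prediction]
Given a state, the prediction procedure is as follows.
\begin{enumerate}
\item Draw a random minor $\Phi$ with $m$ variables, and independent uniform sets $I_1,\dots,I_K\subseteq[m]$.
\item For each $z$ in either list, query $f\circ\Phi_z$ at $\lceil\delta^{-0.95}\rceil$ independent points with law $\pi$. Find an affine function of the $v_j$ and $v_j^2$ which strictly separates the answers, and call its sign $f_z$. If there is no such function, reject.
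\item For $u\in X_m$, let $\hat q_\tau(u)$ be the minimum over $z\in Z_\tau$ of the fraction of sets $I$ among $I_1,\dots,I_K$ for which $f_z(u^I)=f_z(u^{I^c})=\tau$.
\end{enumerate}
We call $u$ \emph{faulty} if the procedure does not reject and $|\hat q_\tau(u)-q_\tau(\Phi u)|>\gamma$ for some $\tau$.
\end{defn}

The procedure makes $O(L\delta^{-0.95})=o(1/\delta)$ queries, after which $\hat q_\tau$ can be evaluated anywhere without a query. It learns each $f_z$ only to accuracy $\delta^{0.9}$. Averaging over $I$ improves this to an accuracy beyond $\delta$.

\begin{lem}\label{faults}
Fix a state and a function $\omega:X_n\to[0,1]$. Run the prediction procedure, and let $u$ be an independent uniform point of $X_m$. Then
\begin{equation}
\E\bigl[\omega(\Phi u)\,\one\{u\text{ is faulty}\}\bigr]\le k^{-400}\,\E\omega+\delta^{1.05}.
\end{equation}
\end{lem}

\begin{proof}
Put $x=\Phi u$, and fix $\tau$ and $z\in Z_\tau$. We pass from $Q_\tau(x,z)$ to its estimate in three steps. If $u$ is faulty then, for some $\tau$ and $z$, one of the steps changes the value by more than $\gamma/3$.

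The first step replaces $Q_\tau(x,z)$ by $Q^h_\tau(x,z)$. The point $x$ is uniform and independent of $h$. By Lemma \ref{cross}(iii) and Chebyshev's inequality, conditional on any value of $x$ this step fails with probability at most $9\gamma^{-2}m^{-1/2}=9k^{-510}$.

The second step replaces $f\circ\Phi_z$ by $f_z$, using (\ref{eq:erase}). Let $A\subseteq\{-1,0,1\}^m$ be the set on which they differ. There are at most $(3^m+1)^{2m+1}$ possible functions $f_z$. So the probability that the procedure returns one with $\pi(A)>\delta^{0.9}$ is at most
\[
(3^m+1)^{2m+1}\exp(-\delta^{-0.05})\le\delta^2.
\]
Suppose that $\pi(A)\le\delta^{0.9}$. The step changes the value by at most $2\psi(u)$, where $\psi(u)=\Pr_I[u^I\in A]$.

In each coordinate, the functions $1$, $\sqrt2\,v_j$ and $2v_j^2-1$ form an orthonormal basis for $\pi$. Putting $v=u^I$ and averaging over $I$ sends them to $1$, $u_j/\sqrt2$ and $0$. Expanding $\one_A$ in the product basis, we see that $\|\psi\|_2\le\|T_{1/\sqrt2}\one_A\|_2$. We apply Lemma \ref{hyper}(iii) with $\lambda=1/4$ and $p=5/2$, which is allowed because $\frac12\le\frac23\cdot4^{-1/5}$. It gives
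\[
\E\psi^2\le\pi(A)^{6/5}\le\delta^{1.08}.
\]
So the second step fails with probability at most $\delta^2+36\gamma^{-2}\delta^{1.08}$.

The third step replaces the average over all $I$ by the average over $I_1,\dots,I_K$. By Hoeffding's inequality it fails with probability at most $2e^{-2k^2/9}\le\delta^2$.

We now sum over the at most $L+2$ members of the lists, bounding $\omega$ by $1$ for the second and third steps.
\end{proof}

We can also estimate a single score directly. To \emph{inspect} a point $x$ for the sign $\tau$, we draw $K$ independent uniform pairs $(h,I)$ for each $z\in Z_\tau$, and query the crossovers $(x,z)_I$ and $(x,z)_{I^c}$. We let $\tilde q_\tau(x)$ be the minimum over $z$ of the fraction of draws in which both answers are $\tau$. An inspection makes $O(KL)=O(k^{365})$ queries. By Hoeffding's inequality,
\begin{equation}\label{eq:inspect}
\Pr\bigl[|\tilde q_\tau(x)-q_\tau(x)|>\gamma\bigr]\le2(L+2)e^{-2k^2}\le\delta^2.
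\end{equation}

The tester has three stages, and every random choice in them is made afresh.

\textbf{Stage 1: the initial state.} Query $L$ uniform points of $X_n$. For each $\tau$, let $Z_\tau$ list those with label $\tau$, and set $t_\tau=12\gamma$.

\textbf{Stage 2: audits.} An audit runs the prediction procedure, and draws $\lceil10/\delta\rceil$ uniform points $u\in X_m$. It treats them in turn, as follows.
\begin{enumerate}
\item Query $x=\Phi u$, and put $\tau=-f(x)$.
\item If $\hat q_\tau(u)\ge t_\tau-2\gamma$, inspect $x$ for $\tau$. Call $x$ \emph{confirmed} if it is inspected and $\tilde q_\tau(x)\ge t_\tau-4\gamma$.
\item If $x$ is confirmed and $t_\tau=6\gamma$, reject.
\item If $x$ is confirmed and $t_\tau=12\gamma$, replace $Z_\tau$ by the single point $x$ and set $t_\tau=6\gamma$. Abandon this audit and start a new one.
\end{enumerate}
The stage ends when an audit finishes without confirming a point. Each list is replaced at most once, so there are at most three audits.

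\textbf{Stage 3: the sample.} Run the prediction procedure. Fix a map $\kappa:[m]\to[m_0]$ with fibres of equal size, draw uniform signs $\chi_1,\dots,\chi_m$, and define $\Lambda:X_{m_0}\to X_m$ by $(\Lambda y)_j=\chi_jy_{\kappa(j)}$. Put $\Psi=\Phi\circ\Lambda$, and draw a standard sample.

If a sample point $y$ has $\hat q_\tau(\Lambda y)\ge t_\tau$ for exactly one $\tau$, give it the label $\tau$. Otherwise, label it by querying $f(\Psi y)$. Then repeat the following.
\begin{enumerate}
\item If the labelled sample is separable, accept.
\item Otherwise choose a minimal non-separable subset, and query $f\circ\Psi$ on it. By Helly's theorem this subset has at most $m_0+2$ points.
\item If all of its labels were correct, reject. If not, correct them.
\end{enumerate}

\begin{lem}\label{complete}
The tester never rejects a halfspace.
\end{lem}

\begin{proof}
Let $f$ be a halfspace. We have seen that the prediction procedure cannot reject. A rejection in Stage 3 is impossible because $f\circ\Psi$ is a halfspace.

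Suppose that an audit rejects at $x$. Then $t_\tau=6\gamma$, so $Z_\tau$ consists of one previously confirmed point $z$, and $f(z)=f(x)=-\tau$. Since $\tilde q_\tau(x)\ge2\gamma>0$, the inspection found two complementary crossovers with label $\tau$. This contradicts Lemma \ref{cross}(i).
\end{proof}

\begin{lem}\label{audits}
For any $f$, the following holds with probability at least $0.97$. Stages 1 and 2 make at most $(30+o(1))/\delta$ queries, and they either reject or end in a state with
\begin{equation}\label{eq:good}
\mu(R)<\delta,\qquad\mu(D)\le2k^{-71}.
\end{equation}
\end{lem}

\begin{proof}
There are $O(1/\delta)$ inspections. By (\ref{eq:inspect}), with probability $1-o(1)$ all of them are accurate to within $\gamma$. We discard the complementary event.

\emph{The number of queries.} If $u$ is not faulty and $\Phi u$ is inspected, then $q_\tau(\Phi u)\ge t_\tau-3\gamma$. The point is therefore confirmed, and the audit stops. So the number of inspections in an audit exceeds the number of its faulty points by at most one. By Lemma \ref{faults} with $\omega=1$, the expected number of faulty points is $O(k^{-400}/\delta)$. Each inspection costs $O(k^{365})$ queries. By Markov's inequality, with probability $1-o(1)$ the inspections cost $o(1/\delta)$ in total. The remaining queries number at most $(30+o(1))/\delta$.

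\emph{The doubtful points.} For the initial state, Lemma \ref{cross}(ii) and a union bound over the $L$ points give
\[
\E\mu(D_\tau)\le52L\gamma=52k^{-72}.
\]
So with probability $1-o(1)$, both initial sets $D_\tau$ have measure at most $k^{-71}$.

We must check that this survives a replacement. Say that $x$ is \emph{unsuitable} for $\tau$ if
\[
\mu\{z:f(z)=\tau,\ Q_\tau(x,z)<7\gamma\}>k^{-71}.
\]
Such a point has initial score $q_\tau(x)\ge7\gamma$ only if all $L$ points of Stage 1 miss this set. That has probability at most $e^{-k^2}$. Each point $\Phi u$ drawn in an audit is uniform, conditional on Stage 1. So with probability $1-o(1)$, no audit draws a point which is unsuitable for some $\tau$ and has initial score at least $7\gamma$ for that $\tau$.

A point $x$ which replaces $Z_\tau$ has initial score at least $12\gamma-5\gamma=7\gamma$, so it is not unsuitable. By the symmetry of $Q_\tau$, the new set $D_\tau$ is exactly the set displayed above. Its measure is therefore at most $k^{-71}$.

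\emph{The misleading points.} Suppose that an audit starts in a state with $\mu(R)\ge\delta$. Then $\alpha=\delta\one_R/\mu(R)$ is a weight. By Lemma \ref{commute} with $j=0$ and $g=1$, we have $\E_u\alpha(\Phi u)\ge3\delta/4$ with probability $1-o(1)$. By Lemma \ref{faults} with $\omega=\alpha$, the faulty points contribute at most $\delta/4$ to this mean with probability $1-o(1)$.

When both hold, the points $u$ which are not faulty and have $\Phi u\in R$ form a set of measure at least $\delta/2$. Any such point is inspected and confirmed if the audit reaches it. The audit's sample misses this set with probability at most $e^{-5}$. So the probability that Stage 2 ends with $\mu(R)\ge\delta$ is at most $3e^{-5}+o(1)<0.025$.
\end{proof}

\begin{lem}\label{final}
Let $f$ be $\eps$-far, and suppose that Stage 3 starts in a state satisfying (\ref{eq:good}). Then with probability at least $0.98$ it rejects after $o(1/\delta)$ queries.
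\end{lem}

\begin{proof}
There is nothing to prove when the prediction procedure rejects, so we describe what happens otherwise. Let $y\in X_{m_0}$ be such that $\Lambda y$ is not faulty, and put $x=\Psi y$ and $\tau=f(x)$.
\begin{itemize}
\item If $x\notin R$, then $\hat q_{-\tau}(\Lambda y)<t_{-\tau}$. So $y$ receives its correct label, and keeps it.
\item If also $x\notin D$, then $\hat q_\tau(\Lambda y)\ge t_\tau$. So $y$ receives this label without a query.
\end{itemize}

For each fixed $y$, the point $\Lambda y$ is uniform and independent of the prediction procedure. Lemma \ref{faults} therefore applies to it. The expected number of labels obtained by a query at the outset is at most
\[
\lceil k^{70}/\delta\rceil\bigl(\mu(R)+\mu(D)+k^{-400}+\delta^{1.05}\bigr)=O\bigl(k^{-1}/\delta\bigr).
\]
Omitting $\mu(D)$, we find that the expected number of wrong labels is $O(k^{-330}/\delta)$. Each pass through the loop makes at most $m_0+2$ queries, and each pass but the last corrects a label. By Markov's inequality, Stage 3 makes $o(1/\delta)$ queries with probability $1-o(1)$.

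It remains to show that it rejects. Put $U=X_n\setminus R$. Since $f$ is $2\delta$-far and $\mu(R)<\delta$, Theorem \ref{minor} applies to $U$ with $m_0$ variables. Let $\alpha$ be the weight that it provides. This weight depends only on $f$ and the state.

The map $\Psi$ is a random minor with $m_0$ variables: the function $\kappa\circ h$ is uniform, and the signs $\sigma_i\chi_{h(i)}$ are uniform and independent of it. So the conclusion of Theorem \ref{minor} holds for $\Psi$ with probability at least $0.99$. By Lemma \ref{faults} with $\omega=\alpha$ and Markov's inequality, with probability $1-o(1)$ we also have
\[
\E_y\bigl[\alpha(\Psi y)\,\one\{\Lambda y\text{ is faulty}\}\bigr]\le\delta k^{-9}/2.
\]
Let $V$ be the set of $y$ for which $\Psi y\in U$ and $\Lambda y$ is not faulty. When both events hold, every halfspace on $X_{m_0}$ disagrees with $f\circ\Psi$ on a subset of $V$ of measure at least $\delta k^{-9}/2$.

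By Lemma \ref{net}, with probability $1-o(1)$ the sample points in $V$ are not separable under their correct labels. They carry those labels throughout Stage 3. The loop therefore never accepts. It terminates because each further pass corrects a label, so it rejects.
\end{proof}

To bound the number of queries on every run, we make the tester stop and accept if it is about to exceed $31/\delta$ queries. By Lemma \ref{complete} it still accepts every halfspace. By Lemmas \ref{audits} and \ref{final}, it rejects every $\eps$-far function within this budget with probability at least $0.95$. Apart from sampling, forming queries and evaluating the estimates, it only solves $\mathrm{poly}(1/\eps)$ linear programs of size $\mathrm{poly}(1/\eps)$.

For completeness we include the standard argument for the matching lower bound. Let $n\ge2\log_2(1/\eps)$, and let $f$ take the value $+1$ at each point independently with probability $4\eps$. By the Chernoff bound, a given halfspace is at distance less than $\eps$ from $f$ with probability at most $\exp(-\eps2^n)\le\exp(-2^{n/2})$. So $f$ is $\eps$-far with probability $1-o(1)$. An algorithm making at most $1/(100\eps)$ queries sees only the value $-1$ with probability at least $0.96$. It then behaves as it does on the constant halfspace $-1$, so it is not an $\eps$-tester. We have proved:

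\begin{thm}[The query complexity of testing halfspaces]\label{main}
\begin{enumerate}
\item For every $n$ and every $\eps\in(0,1)$, there is an $\eps$-tester for halfspaces on $\{\pm1\}^n$ which has one-sided error, makes $O(1/\eps)$ queries and runs in time $n\cdot\mathrm{poly}(1/\eps)$. For $\eps<\eps_0$ it makes at most $62/\eps$ queries.
\item For $\eps<\eps_0$ and $n\ge2\log_2(1/\eps)$, every $\eps$-tester makes $\Omega(1/\eps)$ queries.
\end{enumerate}
\end{thm}

Thus one-sided error costs only a constant factor in testing halfspaces, while by Theorem \ref{nalower} non-adaptivity costs an unbounded one.

\end{document}
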